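\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\coll}{\rightleftharpoons}
\newcommand{\main}{\mathrm{main}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Blow-up for discrete velocity Boltzmann equations]{Blow-up for discrete velocity Boltzmann equations: fast-slow reduction and self-similar solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

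\begin{abstract}
A discrete velocity model of the Boltzmann equation couples free transport to a reversible network of binary elastic collisions. It conserves mass, momentum and energy, and it satisfies the H-theorem. Whether large smooth data always give global smooth solutions in two or more space dimensions is a long-standing question. We answer it in the negative. In every dimension $N\geq2$ we construct a model in which a smooth, nonnegative, compactly supported datum blows up in finite time. The velocities fill a lattice cube, every collision has a positive rate, and there are no spurious collision invariants. We first find a self-similar solution of an irreversible effective network by prescribing its fluxes. We then obtain this network from elastic collisions through two fast-slow limits, and show that the self-similar solution persists before the limits are taken.
\end{abstract}

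\section{Introduction}
Discrete velocity models describe a dilute gas whose particles move with velocities from a finite set $V\subset\R^N$. They were developed by Broadwell \cite{Bro64} and Gatignol \cite{Gat75}, and they serve both as simplified kinetic equations and as numerical schemes. A basic question is whether collisions can concentrate a smooth gas until its density becomes infinite.

A \emph{collision} $r:(a,b)\coll(c,d)$ consists of two different unordered pairs of velocities with
\[
a+b=c+d,\qquad |a|^2+|b|^2=|c|^2+|d|^2 .
\]
The four velocities are then the vertices of a rectangle. The collision has a reaction vector $\gamma_r=\one_c+\one_d-\one_a-\one_b\in\R^V$ and a rate constant $\kappa_r\geq0$. The densities $f=(f_v)_{v\in V}$ solve
\begin{equation}\label{DVM}
\partial_tf_v+v\cdot\nabla_xf_v=Q_v(f),\qquad Q(f)=\sum_{r}\kappa_r\,(f_af_b-f_cf_d)\,\gamma_r. \tag{{\sf DVM}}
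\end{equation}
Each collision is counted once, and its orientation does not matter. This is the usual single-species model with microreversibility. It conserves mass, momentum and energy, and $\sum_vQ_v(f)\log f_v\leq0$.

For flows in one space variable, large data give global bounded solutions in wide classes of models, by work of Nishida and Mimura, Crandall and Tartar, Beale, and Bony; see \cite{NM74,Bea86,Bon87,Tar08}. In higher dimensions, global solutions have been constructed near vacuum and near Maxwellians \cite{Ill82,Kaw83,Bon91}. The large-data problem has remained open \cite{PI88,BF05,Tar08}. In this paper we show that, for the class \eqref{DVM}, global regularity fails in every dimension $N\geq2$.

\textbf{Challenges and strategies:}
There are three obstacles. (i) By the H-theorem, a collision populates a pair of velocities only until $f_cf_d$ reaches $f_af_b$. (ii) The equation is rigid: the rates are constants, and all collisions are binary and supported on rectangles. (iii) Transport does not smooth, so an approximate solution need not be close to an exact one.

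We start from the treatment of fast-slow reaction networks by Gao and Stephan \cite{GS24}. There, fast reactions confine the state to a slow manifold, which is parametrized by a reconstruction map. The limit dynamics is described by fluxes subject to a contracted continuity equation. A path of the limit is then lifted to the full network by reconstructing the fast fluxes. We use this scheme to design a network: we choose the fluxes and the contracted equation first, and then look for fast collisions that produce them.

For (i), the contracted equation ignores some collision products. They are removed quickly and spread over many velocities, so the limit network is irreversible and loses particles. In two dimensions, focusing can outweigh this loss. For (ii), we add fast species of very low density, whose reconstruction map computes the required nonlinear rates. Each rate is applied by a particle that is consumed in one collision and restored in the next, like an enzyme. For (iii), we work with holomorphic self-similar profiles, on which the inverse of the transport operator is compact.

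\textbf{Main result:} By a classical solution we mean the unique maximal smooth solution, whose local existence is standard \cite{Gat75,PI88}.

\begin{thm*}
Let $N\geq2$. There exist an integer $M\geq1$ and rate constants $\kappa_r>0$, one for every collision of $V=\{-M,\dots,M\}^N$, with the following properties.
\begin{enumerate}[(i)]
\item There are nonnegative real-analytic functions $F_v$ on $[-2M,2M]^N$, with $F(0)\neq0$, such that
\begin{equation}\label{selfsim}
f_v(x,t)=\frac1{1-t}\,F_v\Big(\frac{x}{t-1}\Big)
\end{equation}
solves \eqref{DVM} in the cone $\{0\leq t<1,\ |x|_\infty\leq M(1-t)\}$.
\item There is a nonnegative $f^0\in C_c^\infty(\R^N;\R^V)$ whose classical solution has a finite maximal existence time $T$, and $\|f(t)\|_{L^\infty}\to\infty$ as $t\to T$. For any $1\leq p<N$, the datum can be taken arbitrarily small in $L^p$.
\end{enumerate}
\end{thm*}

The only collision invariants of this model are mass, momentum and energy (Lemma \ref{lem:normal}). The functions $F_v$ depend on two coordinates only, which is the least number compatible with the one-dimensional theory. Our rate constants differ by many orders of magnitude and are not functions of the relative velocities alone, and we do not estimate $M$. The theorem does not decide the regularity of the Broadwell model or of the continuous Boltzmann equation.

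The proof proceeds as follows. We construct fluxes for an irreversible network that give a positive self-similar profile (Proposition \ref{prop:flux}). We express these fluxes as functions of the densities, with enough free coefficients to make the linearized profile equation surjective (Proposition \ref{prop:eff}). Such profiles persist when a limit network is replaced by its fast-slow version (Theorem \ref{thm:fs}). A first application of this theorem introduces the enzymes (Proposition \ref{prop:signal}). A second one replaces every remaining idealized reaction by elastic collisions (Proposition \ref{prop:final}).

The closest earlier results concern Broadwell models. Illner \cite{Ill86} showed that in several dimensions the supremum of the data does not control the solution uniformly in time. Bressan and Fonte \cite{BF05} excluded self-similar blow-up for the planar four-velocity model, bounded the possible blow-up rate, and discussed a blow-up scenario. We know of no earlier example of finite-time blow-up for \eqref{DVM}. If transport is replaced by diffusion, quadratic systems with mass control have global classical solutions in all dimensions \cite{FMT20}.

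Several ideas in the proof come from elsewhere. The reconstruction map of \cite{GS24} goes back to \cite{Bot03,MPS21}. The theorems of those papers do not apply here, because our fast species have vanishing density and are transported, so we prove the reduction that we need. Choosing a singular solution first and the nonlinearity afterwards is the method of Pierre and Schmitt \cite{PS97}. Building a circuit inside a conservative quadratic equation is due to Tao \cite{Tao16}. Simulating polynomial kinetics by elementary reactions with fast intermediates, and computing products and quotients by steady states, are known in chemical kinetics \cite{Wil00,BEHL09}. Our source of compactness is familiar from transfer operators \cite{Rue76}.

The paper is organized as follows. Section \ref{sec2} sets up the profile equation. Section \ref{sec3} treats the effective network. Section \ref{sec4} proves the fast-slow reduction theorem, and Section \ref{sec5} applies it to reconstruct the collisions. Section \ref{sec6} completes the proof of the Main Theorem.

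\section{Setup and basic properties of the profile equation}\label{sec2}
In this section we collect the geometry of collisions, derive the equation for self-similar profiles, and introduce the space in which we solve it.

\subsection{Collisions and idealized reactions}
For $a\neq b$, let $\mathbb S(a,b)=\{c:(a-c)\cdot(b-c)=0\}$ be the sphere with diameter $[a,b]$. If $d=a+b-c$, then
\[
|c|^2+|d|^2-|a|^2-|b|^2=2(a-c)\cdot(b-c).
\]
Hence $(a,b)\coll(c,d)$ is a collision exactly when $c\in\mathbb S(a,b)\setminus\{a,b\}$.

\begin{lem}\label{lem:fresh}
Let $a\neq b$ be points of $\Q^2$. There are infinitely many collisions $(a,b)\coll(c,d)$ in $\Q^2$ with $c$ in a given neighborhood of $b$ and $d$ in a given neighborhood of $a$. For all but finitely many of them, $c$ and $d$ avoid a given finite set.
\end{lem}
\begin{proof}
The orthogonal projections of $a$ onto the lines through $b$ with rational slope are rational and dense in $\mathbb S(a,b)$. Moreover $d-a=b-c$.
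\end{proof}

\begin{lem}\label{lem:normal}
Let $V=\{-M,\dots,M\}^N$ with $M\geq1$ and $N\geq2$. If $\psi\in\R^V$ is orthogonal to every $\gamma_r$, then $\psi$ is a linear combination of $1,v_1,\dots,v_N,|v|^2$.
\end{lem}
\begin{proof}
Exchanging one coordinate between two velocities is a collision or is trivial. Hence $\psi(v)=\sum_k\psi_k(v_k)$. The collisions $(v+\mathbf e_k,v-\mathbf e_k)\coll(v+\mathbf e_l,v-\mathbf e_l)$, $k\neq l$, show that all second differences of all the $\psi_k$ equal one constant.
\end{proof}

At intermediate stages we use two idealized reactions.
\begin{itemize}
\item An \emph{annihilation} $(v,m)\to\emptyset$, with $v\neq m$ and rate constant $\kappa$, contributes $-\kappa f_vf_m(\one_v+\one_m)$ to the right-hand side.
\item A \emph{capture} $r:(a,b,m)\to c$ requires $c\in\mathbb S(a,b)\setminus\{a,b\}$. It has the reaction vector $\gamma_r=\one_c-\one_a-\one_b-\one_m$, where $m=a$ is allowed, and its rate is specified separately. Its \emph{by-product} is $d=a+b-c$.
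\end{itemize}
A capture stands for the collision $(a,b)\coll(c,d)$ followed at once by the annihilation of $d$ with $m$.

\subsection{Self-similar profiles}
With $y=x/(t-1)$, the ansatz \eqref{selfsim} turns \eqref{DVM} into the \emph{profile equation}
\begin{equation}\label{profile}
L_vF_v=Q_v(F),\qquad L_vF:=F+(y-v)\cdot\nabla F .
\end{equation}
We take $y\in\R^2$ until Section \ref{sec6}. Put $y_s=v+s(y-v)$. Since $\frac{d}{ds}[sF(y_s)]=(L_vF)(y_s)$, the inverse of $L_v$ on a convex set containing $v$ is the average
\begin{equation}\label{average}
A_vg(y)=\int_0^1g(y_s)\,ds .
\end{equation}
It maps polynomials to polynomials and positive functions to positive functions. For a vector of unknowns, each carrying a velocity, $L$ and $A$ act componentwise.

\subsection{Holomorphic profiles}\label{ss:space}
Let $B\subset\R^2$ be a closed square and $U=\{y\in\C^2:\operatorname{dist}(y,B)<\delta_0\}$. Both will be fixed in Section \ref{sec3}. Let $\X$ be the closure of the complex polynomials in $C(\overline U)$. This is a Banach algebra whose elements are holomorphic in $U$. We call $g\in\X$ \emph{real} if it is fixed by the conjugation $g(y)\mapsto\overline{g(\bar y)}$. Products of Banach spaces carry the maximum norm. For $v\in B$ and $F,g\in\X$, the equation $L_vF=g$ in $U$ is equivalent to $F=A_vg$.

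\begin{lem}\label{lem:transport}
Let $v\in B$.
\begin{enumerate}[(i)]
\item The operator $A_v$ is compact on $\X$ and has norm at most $1$. For each $\eta\in(0,1)$ there is a compact set $K\subset U$ such that
\begin{equation}\label{interior}
\|A_vg\|\leq\eta\|g\|+\sup_K|g|\qquad\text{for all }g\in\X.
\end{equation}
\item Let $\nu\in\X$ satisfy $\Re\nu\geq\nu_0>0$, and let $\eps>0$. Then $\nu$ is invertible in $\X$, and $I+\eps^{-1}A_v\nu$ is an invertible operator on $\X$. For $g\in\X$, the equation
\[
\eps L_vZ+\nu Z=g
\]
has a unique solution $Z\in\X$. It depends holomorphically on $(\nu,g)$, and $\|Z\|\leq\|g\|/\nu_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The set $K=\{y_s:y\in\overline U,\ 0\leq s\leq1-\eta\}$ is compact, and it lies in $U$ by convexity. Splitting \eqref{average} at $s=1-\eta$ gives \eqref{interior}. By Montel's theorem, a bounded sequence in $\X$ has a locally uniformly convergent subsequence. By \eqref{interior}, the image of this subsequence is a Cauchy sequence.

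(ii) For small $\theta>0$ we have $\|1-\theta\nu\|<1$, so $\nu$ is invertible. Let $Z\in\X$ be a solution and $y\in U$. The function $\zeta(s)=sZ(y_s)$ solves $\eps\zeta'+\nu(y_s)\zeta/s=g(y_s)$ and vanishes at $s=0$. Hence
\[
|Z(y)|=\bigg|\frac1\eps\int_0^1\exp\Big(-\frac1\eps\int_s^1\nu(y_\sigma)\frac{d\sigma}\sigma\Big)g(y_s)\,ds\bigg|
\leq\frac{\|g\|}\eps\int_0^1s^{\nu_0/\eps}\,ds\leq\frac{\|g\|}{\nu_0}.
\]
In particular $I+\eps^{-1}A_v\nu$ is injective, so it is invertible by the Fredholm alternative. The solution is $Z=(I+\eps^{-1}A_v\nu)^{-1}\eps^{-1}A_vg$.
\end{proof}

Some rate constants will be treated as additional unknowns $\lambda$.

\begin{defn}\label{def:regular}
Consider finitely many unknowns with velocities in $B$, and a rational map $G(F,\lambda)$ with real coefficients. A \emph{profile} of $LF=G(F,\lambda)$ is a solution with real components $F_i\in\X$ and real $\lambda$, at which the denominators of $G$ are invertible in $\X$. It is \emph{regular} if the derivative of
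\[
\Phi(F,\lambda)=F-AG(F,\lambda)
\]
with respect to $(F,\lambda)$ is surjective there.
\end{defn}

Regularity is unaffected by multiplying the unknowns by nonzero real constants. Since $A$ is compact, $D\Phi$ has a finite-dimensional kernel. At a regular profile it therefore has a bounded right inverse. Averaging this right inverse with its conjugate, we may assume that it commutes with conjugation.

\section{Effective network, fluxes and rates}\label{sec3}
In this section we construct a network of captures with a positive regular profile.

\subsection{Velocities and captures}
Let $\Gamma=\{0,1,2,3\}^2$ and
\[
\mathsf T=\{(i,j)\in\Gamma:\ j-i\equiv0\text{ or }1\pmod4\}.
\]
Every row and every column of $\Gamma$ contains two points of $\mathsf T$. For $\xi\in\mathsf T$, let $\xi^{\rm h}$ and $\xi^{\rm v}$ be the other points of $\mathsf T$ on the horizontal and on the vertical line through $\xi$. Both maps are involutions. The fourth corner $\xi^*=\xi^{\rm h}+\xi^{\rm v}-\xi$ is given, modulo $4$, by
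\[
(i,i)^*=(i-1,i+1),\qquad(i,i+1)^*=(i+1,i).
\]
Thus $\xi\mapsto\xi^*$ maps $\mathsf T$ injectively into $\Gamma\setminus\mathsf T$.

We superpose five rotated copies of this configuration. Put
\[
\mathsf O=\begin{pmatrix}6&-1\\1&6\end{pmatrix},\qquad
\iota(\xi_0,\dots,\xi_4)=\sum_{s=0}^4\mathsf O^s\xi_s,\qquad V_\main=\iota(\mathsf T^5).
\]
The matrix $\mathsf O$ is $\sqrt{37}$ times a rotation by $\arctan(1/6)<\pi/8$. Hence the ten lines spanned by $\mathsf O^s(1,0)$ and $\mathsf O^s(0,1)$ are distinct. The map $\iota$ is injective on $\Gamma^5$: distances between distinct points of $\Gamma$ lie in $[1,3\sqrt2]$ and $3\sqrt2<\sqrt{37}-1$, so the highest differing digit dominates the sum of the lower ones.

For $c=\iota(\xi_0,\dots,\xi_4)\in V_\main$ and $0\leq s\leq4$, let $c^{s,\rm h}$ and $c^{s,\rm v}$ be obtained by replacing $\xi_s$ with $\xi_s^{\rm h}$ and with $\xi_s^{\rm v}$. We introduce the captures
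\begin{equation}\label{maincap}
(c^{s,\rm h},\,c^{s,\rm v},\,c^{s,\rm h})\to c,\qquad c\in V_\main,\quad0\leq s\leq4 .
\end{equation}
The by-product is obtained by replacing $\xi_s$ with $\xi_s^*$. It lies outside $V_\main$ and determines $(c,s)$.

We also need species from which the position $y$ can be read. Fix two distinct $a_0,b_0\in V_\main$. Choose rational points $p_j,p_j'\in\mathbb S(a_0,b_0)$, $j=1,2,3$, and add the captures
\begin{equation}\label{clockcap}
(a_0,b_0,a_0)\to p_j,\qquad(a_0,b_0,p_j)\to p_j'.
\end{equation}
By Lemma \ref{lem:fresh}, we can arrange that these six points and their six by-products are distinct from each other and from all earlier velocities and by-products.

Let $V_0$ consist of $V_\main$ and the points $p_j,p_j'$. Let $\mathcal R_0$ be the set of captures \eqref{maincap} and \eqref{clockcap}. Their by-products are pairwise distinct and lie outside $V_0$, and their first two reactants always lie in $V_\main$.

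Fix an integer $R$ such that $V_0$ and all by-products lie in the open disc $\mathbb D$ of radius $R/5$ about the origin. Put $B=[-2R,2R]^2$. Let $\Sigma$ be a closed triangle that contains $B$ in its interior, and let $\ell=(\ell_1,\ell_2,\ell_3)$ be its barycentric coordinates.

\subsection{Fluxes and the contracted continuity equation}
The next proposition contains the mechanism of the blow-up.

\begin{prop}\label{prop:flux}
There are real polynomials $J_r^0$, $r\in\mathcal R_0$, strictly positive on $\Sigma$, such that the polynomial solution $F^0$ of
\begin{equation}\label{continuity}
LF^0=\sum_{r\in\mathcal R_0}J_r^0\,\gamma_r
\end{equation}
is strictly positive on $B$ and satisfies $F^0_{p_j}=\eta\,\ell_j$, $j=1,2,3$, for some $\eta>0$.
\end{prop}
\begin{proof}
{\bf Step 1:} Continuous fluxes. Let $\phi_c(y)=(1-|y-c|/\rho)_+$, and give the flux $\phi_c$ to each of the five captures \eqref{maincap} that produce $c$. The net source of $v\in V_\main$ is then
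\[
g_v=5\phi_v-\sum_{s=0}^4\big(2\phi_{v^{s,\rm h}}+\phi_{v^{s,\rm v}}\big).
\]
The ten points $v^{s,\rm h},v^{s,\rm v}$ lie in ten different directions from $v$. Choose $\rho>0$ so small that the supports of the $\phi_c$ are disjoint and, for every $v$, each ray from $v$ meets at most one of these ten supports.

If $|y-v|\leq\rho$, then $A_vg_v(y)=5A_v\phi_v(y)\geq5/2$. Now let $|y-v|>\rho$. The number $|y-v|A_vg_v(y)$ is the integral of $g_v$ along the segment $[v,y]$. The integral of $\phi_v$ along this segment is $\rho/2$, and the integral of any $\phi_c$ along a line is at most $\rho$. Therefore
\[
|y-v|\,A_vg_v(y)\geq\tfrac52\rho-2\rho=\tfrac12\rho .
\]
Hence $A_vg_v$ has a positive minimum on $\Sigma$.

{\bf Step 2:} Polynomial fluxes. The operators $A_v$ have norm one on $C(\Sigma)$. We may thus replace the $\phi_c$ by strictly positive polynomial approximations and keep the components in $V_\main$ positive on $\Sigma$.

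Choose $C>\max_j\max_\Sigma|L_{p_j}\ell_j|$. Give the two captures \eqref{clockcap} the fluxes $\eta(C+L_{p_j}\ell_j)$ and $\eta C$. Then $F^0_{p_j}=\eta\ell_j$ and $F^0_{p_j'}=\eta C$. The components in $V_\main$ change by $O(\eta)$, so they stay positive for small $\eta$.
\end{proof}

\begin{rem}
Each capture consumes three particles and produces one. The profile can still sustain itself because the ten consumers of a species lie on different rays and do not shade each other. This is where the second space dimension is used.
\end{rem}

We now fix $\delta_0$ in Section \ref{ss:space} so small that $\Re F_v^0>0$ on $\overline U$ for all $v\in V_0$.

\subsection{Effective rates}
Write $X_j=F_{p_j}$ and $S=X_1+X_2+X_3$. For an integer $D\geq3$, consider the effective system
\begin{equation}\label{effective}
LF=\sum_{r\in\mathcal R_0}J_r(F,\lambda)\,\gamma_r,\qquad
J_r(F,\lambda)=\sum_{|\beta|=D}\lambda_{r,\beta}\,\frac{X^\beta}{S^{D-2}},
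\end{equation}
where $\beta$ runs over multi-indices with three entries.

\begin{prop}\label{prop:eff}
For $D$ large enough there is $\lambda^0$, with all entries positive, such that $(F^0,\lambda^0)$ is a regular profile of \eqref{effective}.
\end{prop}
\begin{proof}
Write $J_r^0(y)=\eta^2P_r(\ell(y))$, with $P_r$ homogeneous of some degree $D_0$. Then $P_r$ is strictly positive on the simplex $\{X\geq0,\ S=1\}$. P\'olya's theorem \cite[Theorem 56]{HLP52} states that for such a form, all coefficients of $S^{D-D_0}P_r$ are positive once $D$ is large. Let $\lambda^0_{r,\beta}$ be these coefficients. Then
\[
J_r(F,\lambda^0)=S^2P_r(X/S).
\]
This function does not depend on $D$. At $F^0$ we have $S=\eta$ and $X/S=\ell$, so it equals $J_r^0$. Thus $(F^0,\lambda^0)$ is a profile.

Let $\mathcal J=D_FJ(F^0,\lambda^0)$, a bounded operator independent of $D$, and put $\mathcal G\psi=\sum_r\psi_r\gamma_r$. As $\lambda$ varies, $J(F^0,\lambda)$ runs through the space $\mathcal P_D$ of all vectors of polynomials in $y$ of degree at most $D$. So we must solve
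\[
\varphi-A\mathcal G(\mathcal J\varphi+\pi)=h,\qquad\varphi\in\X^{V_0},\quad\pi\in\mathcal P_D,
\]
for any given $h\in\X^{V_0}$. With $\varphi=h+A\mathcal G\psi$, it suffices to solve the flux equation
\[
(I-\mathcal JA\mathcal G)\psi-\pi=\mathcal Jh .
\]
Since $A$ is compact, the range of $I-\mathcal JA\mathcal G$ is closed and has finite codimension in $\X^{\mathcal R_0}$. Polynomials are dense, so they span the finite-dimensional quotient. Hence $\mathcal P_D$ spans it for all large $D$.
\end{proof}

We fix such a $D$ for the rest of the paper.

\section{Fast-slow reduction for regular profiles}\label{sec4}
In this section we lift regular profiles from a limit system to a fast-slow system. There are slow unknowns $u$, fast unknowns $Z=(Z_1,\dots,Z_k)$ and passive unknowns $W$, all with velocities in $B$. They satisfy
\begin{equation}\label{fs}
\begin{aligned}
Lu&=G(u,Z,\lambda)+\eps h^u,\\
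\eps_jLZ_j+\nu_j(u)Z_j&=\sigma_j(u,Z_1,\dots,Z_{j-1},\lambda)+\eps h_j,\qquad 1\leq j\leq k,\\
LW&=g(u,Z,\lambda)+\eps h^W,
\end{aligned}
\end{equation}
where $0<\eps_j\leq\eps$. We make the following assumptions.
\begin{itemize}
\item The real polynomials $G,\nu_j,\sigma_j$ do not depend on $\eps$, and neither do the number and the velocities of the slow and fast unknowns.
\item The number and the velocities of the passive unknowns may depend on $\eps$.
\item The components of $g$ and of $h=(h^u,h_j,h^W)$ are real polynomials, those of $h$ in all of $(u,Z,W,\lambda)$. They may depend on $\eps$, but their degrees and the sums of the absolute values of their coefficients are uniformly bounded.
\end{itemize}
In particular, $g$, $h$ and their derivatives are bounded on bounded sets, uniformly in $\eps$.

The \emph{reconstruction map} $Z=\sR(u,\lambda)$ is defined recursively by $Z_j=\sigma_j/\nu_j$. The \emph{reduced system} is
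\begin{equation}\label{reduced}
Lu=G(u,\sR(u,\lambda),\lambda).
\end{equation}

\begin{thm}[Persistence of regular profiles]\label{thm:fs}
Let $(u^0,\lambda^0)$ be a regular profile of \eqref{reduced} with $\Re\nu_j(u^0)>0$ on $\overline U$ for all $j$. Put $Z^0=\sR(u^0,\lambda^0)$. Then, for small $\eps$, system \eqref{fs} has a regular profile $(u,Z,W,\lambda)$, bounded uniformly in $\eps$. As $\eps\to0$, we have $(u,\lambda)\to(u^0,\lambda^0)$ in norm, and
\[
Z-Z^0\to0,\qquad W-Ag(u^0,Z^0,\lambda^0)\to0\qquad\text{uniformly on }B.
\]
\end{thm}
\begin{proof}
Let $\mathcal B$ be an open ball about $(u^0,\lambda^0)$ in the complex Banach space, on which $\Re\nu_j(u)\geq\nu_0>0$. Constants below do not depend on $\eps$.

{\bf Step 1:} Elimination of $Z$ and $W$. Let $(u,\lambda)\in\mathcal B$. In the last two lines of \eqref{fs}, replace $(\eps h_j,\eps h^W)$ by a vector $\omega$ with components in $\X$ and $\|\omega\|<2$. By Lemma \ref{lem:transport}, we can solve successively for $Z_1,\dots,Z_k$ and $W$. The solution $\mathcal T(u,\lambda,\omega)$ is holomorphic and bounded by a constant.

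The map that sends $\omega$ to $(\eps h_j,\eps h^W)$, evaluated at this solution, is therefore holomorphic and bounded by $C\eps$. By Cauchy's estimate, it is a contraction of the closed unit ball for small $\eps$. Its fixed point is holomorphic in $(u,\lambda)$, as a uniform limit of iterates. We obtain uniformly bounded holomorphic maps $Z_\eps(u,\lambda)$ and $W_\eps(u,\lambda)$ that solve the last two lines of \eqref{fs}. They commute with conjugation.

{\bf Step 2:} Convergence of the slow equation. Let $K\subset U$ be compact. Cauchy's estimate in $y$ gives $|\eps_jLZ_{\eps,j}|\leq C_K\eps$ on $K$. Induction on $j$ in the fast equations then yields
\begin{equation}\label{slowmanifold}
\sup_K|Z_\eps(u,\lambda)-\sR(u,\lambda)|\leq C_K\eps\qquad\text{for all }(u,\lambda)\in\mathcal B.
\end{equation}
Define
\[
\Phi_\eps(u,\lambda)=u-A\big[G(u,Z_\eps,\lambda)+\eps h^u(u,Z_\eps,W_\eps,\lambda)\big],\qquad
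\Phi_0(u,\lambda)=u-AG(u,\sR,\lambda).
\]
The difference of the two arguments of $A$ is bounded in $\X$. By \eqref{slowmanifold}, it tends to zero on compact subsets of $U$. So \eqref{interior} shows that $\Phi_\eps\to\Phi_0$ in norm, uniformly on $\mathcal B$. These maps are holomorphic, so $D\Phi_\eps\to D\Phi_0$ uniformly on the concentric ball of half the radius.

{\bf Step 3:} Existence. Let $\mathcal E$ be a bounded right inverse of $D\Phi_0(u^0,\lambda^0)$ that commutes with conjugation. Consider
\[
\zeta\mapsto\zeta-\Phi_\eps\big((u^0,\lambda^0)+\mathcal E\zeta\big).
\]
On a sufficiently small fixed ball about $0$, its derivative has norm at most $1/2$ for small $\eps$. Its value at $0$ tends to zero. Hence it has a unique fixed point in that ball, which is real and tends to zero.

This gives a real zero $(u,\lambda)$ of $\Phi_\eps$ at which $D\Phi_\eps\,\mathcal E$ is invertible. Together with $Z_\eps$ and $W_\eps$, it is a profile of \eqref{fs}. The limit of $Z$ follows from \eqref{slowmanifold} with $K=B$. The limit of $W$ follows from $W=A(g+\eps h^W)$, since $B$ is convex and contains all the velocities.

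{\bf Step 4:} Regularity. Write the last two lines of \eqref{fs} as $(Z,W)=\mathcal S(u,Z,W,\lambda)$, where
\[
\mathcal S_j=(\eps_jL+\nu_j(u))^{-1}(\sigma_j+\eps h_j),\qquad\mathcal S^W=A(g+\eps h^W).
\]
By triangularity, $D_{(Z,W)}\mathcal S=\mathcal N+O(\eps)$, where $\mathcal N$ is uniformly bounded and $\mathcal N^{k+1}=0$. Thus $I-D_{(Z,W)}\mathcal S$ is invertible for small $\eps$.

For the full system, the fast and passive components of the map $\Phi$ of Definition \ref{def:regular} are
\[
\big(I+\eps_j^{-1}A\nu_j(u)\big)(Z_j-\mathcal S_j)\qquad\text{and}\qquad W-\mathcal S^W.
\]
By Lemma \ref{lem:transport}(ii), their derivative with respect to $(Z,W)$ is invertible. The Schur complement of this block in $D\Phi$ is $D\Phi_\eps$, which is surjective by Step 3. Hence $D\Phi$ is surjective.
\end{proof}

Below, $O(\eps)$ in an equation means $\eps$ times a polynomial with the bounds required of $h$.

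\section{Reconstruction of the effective network by elastic collisions}\label{sec5}
We apply Theorem \ref{thm:fs} twice. The first application makes all rates quadratic, and the second turns all reactions into collisions.

\subsection{Chains of signal velocities}
Let $\alpha=(r,\beta)$ index a term of \eqref{effective}. Throughout this section, $r$ is the capture $(a,b,m)\to c$ with by-product $d$, and we suppress the dependence of velocities on $\alpha$. Write $X^\beta=X_{j_1}\cdots X_{j_D}$, and set
\[
\begin{gathered}
q_k=p_{j_k}\quad(1\leq k\leq D),\qquad q_{D+1}=b,\\
\mathcal M_1=\mathcal M_2=\{a\},\qquad\mathcal M_k=\{p_1,p_2,p_3\}\quad(3\leq k\leq D),\qquad\mathcal M_{D+1}=\{b\}.
\end{gathered}
\]
With $\nu_k=\sum_{v\in\mathcal M_k}F_v$, the recursion $Z_0=F_a$, $Z_k=Z_{k-1}F_{q_k}/\nu_k$ gives
\begin{equation}\label{monomial}
Z_{D+1}F_a=\frac{X^\beta}{S^{D-2}} .
\end{equation}
Each $Z_k$ will be the rescaled density of a new velocity $z_k$. The last of these is the enzyme.

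\begin{lem}\label{lem:geometry}
For every $\alpha$ there are rational velocities $z_k,w_k$ $(1\leq k\leq D+1)$ and $e'$, of modulus less than $R$, such that with $z_0=a$ and $e=z_{D+1}$ the following are collisions:
\[
(z_{k-1},q_k)\coll(z_k,w_k),\qquad(e,a)\coll(e',c),\qquad(e',b)\coll(e,d).
\]
All these new velocities, for all $\alpha$, can be chosen distinct from each other, from $V_0$ and from the by-products.
\end{lem}
\begin{proof}
We treat one $\alpha$ after another. For $1\leq k\leq D-1$, Lemma \ref{lem:fresh} gives new velocities $z_k$ near $q_k$ and $w_k$ near $z_{k-1}$, both in $\mathbb D$. The lemma applies because $z_{k-1}\neq q_k$: indeed $z_0\in V_\main$, and the later $z_{k-1}$ are new.

For $k=D$ there are again infinitely many rational $z_D\in\mathbb S(z_{D-1},q_D)\cap\mathbb D$ with $w_D=z_{D-1}+q_D-z_D\in\mathbb D$. Given one of them, let $e$ be its orthogonal projection onto the line through $b$ and $c$, and put
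\[
w_{D+1}=z_D+b-e,\qquad e'=e+a-c .
\]
These points are rational. Let $\Pi$ be the linear part of the projection. As functions of $z_D$, the five points $z_D,w_D,e,w_{D+1},e'$ are affine, with linear parts $I,-I,\Pi,I-\Pi,\Pi$. These are nonzero, and they are pairwise different except for those of $e$ and $e'$, which differ by the constant $a-c\neq0$. A nonconstant affine map takes a given value at no more than two points of a circle. So for all but finitely many $z_D$, the five points are new and distinct.

By construction, $(z_D-e)\cdot(b-e)=0$. The vector $a-c$ is orthogonal to the line through $b$ and $c$, so also
\[
(e-c)\cdot(a-c)=0,\qquad(e'-e)\cdot(b-e)=0 .
\]
The three remaining momentum balances hold by the definitions of $w_{D+1}$, $e'$ and $d$. This gives the stated collisions. Finally, $e$ and $w_{D+1}$ are within $|z_D-b|<2R/5$ of $b$. Hence they have modulus less than $3R/5$, and $|e'|<R$.
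\end{proof}

The bound $R$ does not depend on $D$. This matters, because $B$ was fixed before $D$ was chosen.

\subsection{First fast-slow limit: computing the rates}
Let $V_1$ consist of $V_0$ and all the $z_k,w_k$. For $\eps>0$ put $\theta=\eps^{-2D-2}$. We define a network on $V_1$ by the following reactions, for every $\alpha$ and $1\leq k\leq D+1$:
\begin{enumerate}[(a)]
\item the collision $(z_{k-1},q_k)\coll(z_k,w_k)$, with rate constant $\eps$;
\item the annihilations $(z_k,v)\to\emptyset$, $v\in\mathcal M_k$, with rate constant $1/\eps$;
\item the capture $r$ with flux $\theta\lambda_\alpha F_eF_a$, which does not change the enzyme $e$.
\end{enumerate}

\begin{prop}\label{prop:signal}
For small $\eps$, the profile equation of this network has a regular profile $(F^1,\lambda^1)$. All entries of $\lambda^1$ are positive, all components of $F^1$ are strictly positive on $B$, and $\Re F_v^1>0$ on $\overline U$ for $v\in V_0$.
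\end{prop}
\begin{proof}
Put $F_{z_k}=\eps^{2k}Z_k$ and $F_{w_k}=\eps^{2k-1}W_k$ for $k\geq1$, and $Z_0=F_a$. The net flux of collision (a) is
\[
\eps^{2k-1}\big(Z_{k-1}F_{q_k}-\eps^{2k+1}Z_kW_k\big),
\]
and the flux of an annihilation (b) is $\eps^{2k-1}Z_kF_v$. Both are $O(\eps)$. The flux of (c) is $\lambda_\alpha Z_{D+1}F_a$.

Divide the equations of $z_k$ and $w_k$ by $\eps^{2k-1}$. The next collision in the chain also consumes $z_k$, but after this division it contributes only $O(\eps^2)$. With $u=(F_v)_{v\in V_0}$, we obtain
\begin{align*}
Lu&=\sum_{\alpha=(r,\beta)}\lambda_\alpha Z_{D+1}F_a\,\gamma_r+O(\eps),\\
\eps L_{z_k}Z_k+\nu_kZ_k&=Z_{k-1}F_{q_k}+O(\eps),\\
L_{w_k}W_k&=Z_{k-1}F_{q_k}+O(\eps).
\end{align*}
This has the form \eqref{fs}. By \eqref{monomial}, its reduced system is \eqref{effective}. We have $\Re\nu_k>0$ on $\overline U$ at $F^0$, so Proposition \ref{prop:eff} and Theorem \ref{thm:fs} give a regular profile. The limits of $Z_k$ and $W_k$ are strictly positive on $B$, and $(u,\lambda)\to(F^0,\lambda^0)$ in norm. The stated signs follow.
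\end{proof}

We fix such an $\eps$. From now on, constants may depend on it.

\subsection{Second fast-slow limit: elastic collisions only}\label{ss:second}
Let $0<\tau<1$ satisfy $\tau^{-2}\geq1/\eps$, and put $n=\lceil\tau^{-2}\rceil$. We keep the collisions (a) and make three changes.

\emph{Captures.} For every $\alpha$, replace (c) by the two collisions
\begin{equation}\label{cycle}
(e,a)\coll(e',c)\ \text{ with rate constant }\theta\lambda_\alpha,\qquad
(e',b)\coll(e,d)\ \text{ with rate constant }\tau^{-1}.
\end{equation}
For every $r\in\mathcal R_0$, add the annihilation $(d,m)\to\emptyset$ with rate constant $\tau^{-2}$.

\emph{Annihilations.} Replace each annihilation $(v,v')\to\emptyset$, including those just added, by $n$ collisions $(v,v')\coll(w,w')$. If the annihilation had rate constant $\kappa$, each of these collisions has rate constant $\kappa/n$. By Lemma \ref{lem:fresh}, all these \emph{waste velocities} $w,w'$ can be chosen rational, new, distinct and of modulus less than $R$. Let $V_2\subset\Q^2$ be the set of all velocities used so far.

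\emph{Completion to a lattice.} Let $n_0$ be a common denominator of $V_2$, and put
\[
V_*=n_0^{-1}\mathbb Z^N\cap[-R,R]^N .
\]
We identify $V_2$ with $V_2\times\{0\}\subset V_*$. Let $n_*$ be the number of collisions of $V_*$, and add $\delta=\tau/(nn_*)$ to the rate constant of every one of them. For $v\in V_*$, the operator $L_v$ is formed with the first two coordinates of $v$.

The result is a collision operator $Q$ of the form \eqref{DVM} on $V_*$. All its rate constants are positive if the $\lambda_\alpha$ are.

\begin{prop}\label{prop:final}
For small $\tau$, the equation $LF=Q(F)$ has a profile $(F,\lambda)$ with all $\lambda_\alpha>0$. On $B$, we have $F_v>0$ for $v\in V_2$ and $F_v\geq0$ for all $v\in V_*$.
\end{prop}
\begin{proof}
{\bf Step 1:} Scaling. The slow unknowns are $u=(F_v)_{v\in V_1}$. Put
\[
F_{e'}=\tau Y_\alpha,\qquad F_d=\tau^2Y_r,\qquad F_w=W_w/n\quad\text{for waste velocities }w .
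\]
The net fluxes of the two collisions \eqref{cycle} are
\[
\theta\lambda_\alpha(F_eF_a-\tau Y_\alpha F_c)\qquad\text{and}\qquad Y_\alpha F_b-\tau F_eY_r .
\]
The $n$ collisions that replace an annihilation have the total net flux
\[
\kappa F_vF_{v'}-\frac{\kappa}{n^3}\sum_{(w,w')}W_wW_{w'} .
\]
Since $\kappa\leq\tau^{-2}\leq n$, the coefficients of the last term add up to $\kappa/n^2\leq\tau^2$. The first term is $\eps^{-1}F_vF_{v'}$ for the annihilations (b), and $Y_rF_m$ for $(d,m)\to\emptyset$.

In the new unknowns, the added rate constant $\delta$ contributes to each equation a polynomial whose coefficients have absolute sum at most $2n_*\delta$. This is $O(\tau)$ even after the waste equations are multiplied by $n$. Therefore
\begin{align*}
\tau L_{e'}Y_\alpha+F_bY_\alpha&=\theta\lambda_\alpha F_eF_a+O(\tau),\\
\tau^2L_dY_r+F_mY_r&=F_b\textstyle\sum_\beta Y_{(r,\beta)}+O(\tau),\\
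L_wW_w&=\kappa F_vF_{v'}+O(\tau)\qquad\text{for waste }w\text{ created by }(v,v'),\\
L_vF_v&=O(\tau)\qquad\text{for }v\in V_*\setminus V_2 .
\end{align*}
Up to $O(\tau)$, the slow equations are those of Proposition \ref{prop:signal}, with the contribution of (c) replaced by
\begin{equation}\label{replaced}
\sum_\alpha\Big[\theta\lambda_\alpha F_eF_a(\one_c-\one_a-\one_e)+Y_\alpha F_b(\one_e-\one_b)\Big]-\sum_rY_rF_m\one_m .
\end{equation}

{\bf Step 2:} Reduction. This system has the form \eqref{fs}, with $\tau$ in place of $\eps$. The fast unknowns are the $Y_\alpha$ followed by the $Y_r$. The passive unknowns are the $W_w$ and the $F_v$ with $v\in V_*\setminus V_2$. The reconstruction map is determined by
\[
Y_\alpha F_b=\theta\lambda_\alpha F_eF_a,\qquad Y_rF_m=\sum_{\alpha=(r,\beta)}\theta\lambda_\alpha F_eF_a ,
\]
where the last sum runs over $\beta$. Inserting this into \eqref{replaced} cancels the enzyme components and leaves $\sum_\alpha\theta\lambda_\alpha F_eF_a\gamma_r$. So the reduced system is exactly that of Proposition \ref{prop:signal}.

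Since $b,m\in V_0$, the functions $F^1_b$ and $F^1_m$ have positive real part on $\overline U$. Theorem \ref{thm:fs} thus gives a profile for small $\tau$, with $\lambda\to\lambda^1$. All its densities are bounded by a constant $C$ independent of $\tau$. The limits of $u$, $Y_\alpha$ and $Y_r$ are strictly positive on $B$. So are the limits of the sources $\kappa F_vF_{v'}$, of which there are finitely many. Hence $F_v>0$ on $B$ for all $v\in V_2$, once $\tau$ is small.

{\bf Step 3:} Nonnegativity. Suppose that the minimum of $F_v(y)$ over $v\in V_*$ and $y\in B$ is $-\mu<0$, and consider a pair $(v,y)$ that attains it. Then $v\notin V_2$, so every collision involving $v$ has rate constant $\delta$.

The segment from $y$ to $(v_1,v_2)$ lies in $B$. By minimality, the transport term in $L_vF_v(y)$ is nonpositive, so $L_vF_v(y)\leq-\mu$. On the other hand, all densities at $y$ are at least $-\mu$ and have modulus at most $C$. Each gain term of $Q_v$ is therefore at least $-\delta C\mu$. Each loss term has the form $-\delta F_vF_{v'}=\delta\mu F_{v'}$, which is also at least $-\delta C\mu$. Thus
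\[
-\mu\geq Q_v(F(y))\geq-2Cn_*\delta\,\mu\geq-2C\tau\mu ,
\]
which is impossible for $2C\tau<1$.
\end{proof}

\section{Identification of the blow-up solution}\label{sec6}
It remains to pass from the profile to a solution of the Cauchy problem.

\begin{proof}[Proof of the Main Theorem]
{\bf Step 1:} The self-similar solution. Fix $\tau$ and $(F,\lambda)$ as in Proposition \ref{prop:final}. Put $M=n_0R$, so that $V=n_0V_*=\{-M,\dots,M\}^N$. Multiplication by $n_0$ maps the collisions of $V_*$ bijectively onto those of $V$, and we carry the rate constants along. Define
\[
\widetilde F_{n_0v}(y)=F_v(y_1/n_0,\,y_2/n_0),\qquad y\in[-2M,2M]^N .
\]
These functions are real-analytic and nonnegative. They satisfy \eqref{profile} in $N$ variables, and $\widetilde F(0)\neq0$. Hence \eqref{selfsim}, with $\widetilde F$ in place of $F$, defines a solution $\bar f$ of \eqref{DVM} in the cone. This proves (i).

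{\bf Step 2:} Blow-up. Let $\chi\geq0$ be smooth, supported in $(-2M,2M)^N$, and equal to $1$ on $[-M,M]^N$. Put $f^0(x)=\chi(x)\widetilde F(-x)$. By the local theory, the classical solution $f$ with this datum is nonnegative and locally bounded in time on its maximal interval $[0,T)$. If $T<\infty$, then $\|f(t)\|_{L^\infty}\to\infty$ as $t\to T$.

Since $|v|_\infty\leq M$ for all $v\in V$, every backward characteristic from a point of the cone stays in the cone. Let
\[
\Delta(t)=\max_{|x|_\infty\leq M(1-t)}|f(x,t)-\bar f(x,t)| .
\]
Both solutions have the same initial values on the base of the cone. Integration along characteristics gives $\Delta(t)\leq C\int_0^t\Delta(s)\,ds$ on each compact subinterval of $[0,\min\{T,1\})$. By Gronwall's lemma, $\Delta=0$. In particular,
\[
f(0,t)=\frac{\widetilde F(0)}{1-t}\qquad\text{for }0\leq t<\min\{T,1\}.
\]
This is unbounded as $t\to1$, so $T\leq1$.

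{\bf Step 3:} Small data. For $\mu>0$, the function $\mu f(\mu x,\mu t)$ solves the same equation and blows up at time $T/\mu$. Its datum has $L^p$ norm $\mu^{1-N/p}\|f^0\|_{L^p}$. For $p<N$ this tends to zero as $\mu\to\infty$, which completes the proof of (ii).
\end{proof}

\begin{rem}
Step 2 uses only the values of the datum on $[-M,M]^N$. Outside a neighborhood of this cube, the datum may for instance equal a constant Maxwellian. The proof shows $T\leq1$; it does not exclude an earlier singularity outside the cone.
\end{rem}

\end{document}
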